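\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\p{\partial}
\def\e{\epsilon}
\def\u{\mathbf u}
\def\v{\mathbf v}
\def\w{\mathbf w}
\def\m{\mathbf m}
\def\K{\mathbf K}
\def\D{\mathbb D}
\def\L{\mathcal L}
\def\M{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Rotating transonic shocks]{Self-sustained rotating transonic shocks in a hemispherical shell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct time-periodic transonic shocks for the three dimensional full Euler equations with steady, spherically symmetric boundary data. For every polytropic gas, every supersonic source flow and every sufficiently long hemispherical shell, there are constant exit pressures at which the shock front takes a non-spherical shape and rotates forever. These solutions bifurcate from the spherical shock of Courant and Friedrichs, and the bifurcation points become dense among the shock positions as the length grows. No spectral hypothesis is made. We show that the shock amplifies certain sound waves of low frequency, through the entropy and vorticity that it sheds, and we compute the frequencies at which this gain equals the loss at the exit. In the rotating frame the nonlinear problem is a free boundary problem which is elliptic at the shock and of mixed type further out. It is solved with a Clebsch form of the deformation-curl system and a multiplier estimate without loss of derivatives.
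\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the time-dependent behavior of a transonic shock in a divergent nozzle. In the description of Courant and Friedrichs \cite[Section 147]{CF}, a supersonic stream meets a shock whose position and strength adjust themselves to the pressure of the receiver. A basic question is whether this adjustment must end in a steady state. We show that it need not, even when the nozzle and all the data are symmetric. The gas obeys the Euler equations
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho\u)=0,\\
\p_t(\rho\u)+\dv(\rho\u\otimes\u)+\nabla P=0,\\
\p_t\big(\rho(\tfrac12|\u|^2+h)-P\big)+\dv\big(\rho(\tfrac12|\u|^2+h)\u\big)=0,
\end{cases}
\end{equation}
where $\rho,\u,P,h$ are the density, velocity, pressure and enthalpy. It is polytropic with exponent $\gamma>1$, and we normalize the entropy $S$ so that
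\[
\rho=e^{-S}P^{1/\gamma},\qquad h=\frac{\gamma P}{(\gamma-1)\rho},\qquad dh=h\,dS+\frac{dP}{\rho}.
\]
The sound speed $c$ is given by $c^2=(\gamma-1)h$.

We use the spherical coordinates $x=r(\cos\theta,\sin\theta\cos\varphi,\sin\theta\sin\varphi)$. As in \cite{W}, the nozzle is the hemispherical shell $\mathcal N=\{x_1>0,\ r_1<r<r_2\}$. A constant supersonic state with outward radial velocity is prescribed at $r=r_1$. The other boundary conditions are
\begin{equation}\label{bc}
u_1=0\quad\text{on } x_1=0,\qquad P=P_e\quad\text{on } r=r_2,
\end{equation}
with a constant $P_e$. The steady symmetric solutions are classical \cite{CF,XY}.

\begin{proposition}\label{background}
The incoming state extends to a steady supersonic flow $(\rho^-,U^-\mathbf e_r,S^-)$ on $r\ge r_1$, in which $j=r^2\rho^-U^-$ and $B=\frac12(U^-)^2+h^-$ are constant. For every $r_s>r_1$ there is a unique steady subsonic radial flow $(\bar\rho,U\mathbf e_r,\bar S)$, with the same $j$ and $B$, which is joined to it by an entropy increasing shock at $r=r_s$. This flow is defined on a neighborhood of $[r_s,\infty)$. Its pressure $\bar P(r_2;r_s)$ at the exit is strictly decreasing in $r_s\in(r_1,r_2)$.
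\end{proposition}

We call this the background solution. Its stability under steady perturbations has been studied in two dimensions \cite{LXY13}, for axisymmetric flows \cite{WXX}, and in three dimensions under a structure condition \cite{LXY16}. Weng and Xin \cite{WX} treated cylindrical shocks without such a condition. Weng \cite{W} then proved that every background solution in $\mathcal N$ is structurally stable, and locally unique among steady flows.

The dynamical results known to us concern flows that depend on one space variable. In that setting the shock in a divergent nozzle is stable under various hypotheses; see Liu \cite{Liu}, Xin and Yin \cite{XY}, Rauch, Xie and Xin \cite{RXX}, and Ohnawa and Suzuki \cite{OS}. Time-periodic transonic shocks have been constructed there in response to time-periodic data \cite{QWYZ}. On the other hand, shocks are seen to oscillate by themselves in diffuser experiments \cite{BSK}, and rotating shocks appear in simulations of accretion flows \cite{BM}. For viscous shocks, Texier and Zumbrun \cite{TZ} derived a Hopf bifurcation from an assumed crossing of eigenvalues. We know of no earlier proof that a transonic shock of \eqref{euler} can oscillate under steady data.

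Let $\mathcal O_t$ be the rotation by the angle $\Omega t$ about the $x_1$-axis. A flow is called \emph{rotating with speed $\Omega$} if
\[
(\rho,S)(t,x)=(\rho,S)(0,\mathcal O_t^{-1}x),\qquad \u(t,x)=\mathcal O_t\u(0,\mathcal O_t^{-1}x).
\]
Put $\nu_m=(5m-1)/3$. Our main result is the following.

\begin{theorem}\label{main}
Fix $\gamma>1$, the incoming flow, a nonempty open interval $I\subset(r_1,\infty)$, an even integer $n\ge4$, and an integer $m\ge4$ with $m\equiv3,4,5,6$ or $7\pmod{12}$. There are constants $c_*,C_*>0$ such that for every $r_2\ge C_*$ one can find $\e_0>0$ and at least $c_*r_2^{1-2/\nu_m}$ disjoint intervals
\[
J\subset\big[c_*r_2^{-2/\nu_m},\,C_*r_2^{-2/\nu_m}\big]
\]
with the following property. For each $J$ and each $\e\in(0,\e_0)$ there are $\Omega\in J$, $r_s\in I$, and a piecewise $C^2$ entropy solution of \eqref{euler}--\eqref{bc} with $P_e=\bar P(r_2;r_s)$, rotating with speed $\Omega$, such that:
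\begin{enumerate}[(i)]
\item It has a single shock $r=r_s+\e\eta(\theta,\varphi-\Omega t)$, where $\eta\in H^{n+1}(\mathbb S^2)$ and
\[
\|\eta-\sin^m\theta\cos m\varphi\|_{H^n(\mathbb S^2)}\to0\quad\text{as }\e\to0.
\]
\item Ahead of the shock it is the given supersonic flow. Behind the shock it is subsonic, and it differs from the background solution by $O(\e)$ in $H^n$.
\item Its least period in time is $2\pi/(m\Omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Each of these solutions has exactly the boundary data of a steady spherical shock. Letting $\e\to0$ along a subsequence gives a position $r_s^*\in I$ at which rotating shocks bifurcate from the steady one. Hence the local uniqueness in \cite{W} does not extend to time-periodic flows, and the spherical shocks near $r_s^*$ have no uniform basin of attraction. There is no restriction on $\gamma$ or on the strength of the shock. For $m=5$ one obtains at least $c_*r_2^{3/4}$ families, with speeds comparable to $r_2^{-1/4}$.
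\end{remark}

\begin{remark}
The result is local in the amplitude and is proved only for long shells. We do not determine the direction of the bifurcation or the stability of the rotating shocks. Reflection of sound by the exit condition in \eqref{bc} is an essential part of the mechanism.
\end{remark}

The mechanism is as follows. A sound wave of small frequency $\omega$ and spherical degree $\ell$ shakes the shock, which sheds a wave of entropy and vorticity. This wave drifts outward with a speed comparable to $r^{-2}$ and radiates sound again at the distance $\omega^{-1/3}$. Such advective-acoustic cycles were studied by Foglizzo and Tagger \cite{FT,F} for accretion under gravity. Here we compute the phase of the returning wave. The relative gain of acoustic energy is a positive multiple of $-\sin(\pi(\ell+4)/6)\,\omega^{\nu_\ell}$, while the relative loss at the exit is comparable to $r_2^{-2}$. Neutral modes occur where the two balance.

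The usual Hopf theorems do not apply to this quasilinear hyperbolic problem with a free boundary, so we look for solutions that are steady in a rotating frame. Since $\Omega\to0$ and $\Omega r_2\to\infty$, the acoustic equation in that frame is elliptic near the shock and hyperbolic in most of the shell. We control it by combining the weak dissipation at the exit with a Morawetz multiplier \cite{M}. Related estimates for equations of mixed type appear in \cite{T,WXY,WY}. In the hyperbolic region the vorticity would cost one derivative. We avoid this loss by making the rotational part of the velocity divergence free, so that it enters the deformation equation of \cite{WX19} only through its derivative along streamlines.

Section \ref{reform} reformulates the problem and contains the linear theory. Section \ref{proof} proves Theorem \ref{main}. The low frequency asymptotics are derived in the Appendix.

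\section{The reformulation of the rotating shock problem}\label{reform}

We work in the full spherical shell, with flows that are invariant under the reflection $x_1\to-x_1$ and under the rotation by $2\pi/m$ about the $x_1$-axis. Such flows will be called \emph{symmetric}. They satisfy the slip condition in \eqref{bc}. We write $R=r_2$ and $\D=\{r_s<r<R\}$. The position $r_s$ ranges over a compact interval $[r_a,r_b]\subset I$, and all estimates are uniform on it.

\subsection{The deformation-curl system in the rotating frame}
Let $\K=(0,-x_3,x_2)$. For a rotating flow, $\p_t=-\Omega\p_\varphi$ on scalars. We use $\p_t$ as an abbreviation for this operator from now on. Put
\begin{equation}\label{rot}
\v=\u-\Omega\K,\qquad h=B-\tfrac12|\u|^2+\Omega\K\cdot\u .
\end{equation}
We use the Clebsch representation of the velocity; see \cite{SW}.

\begin{lemma}\label{clebsch}
Suppose that $\Psi,\beta,S\in C^2$, that $h>0$ is given by \eqref{rot}, and that
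\begin{gather}
\u=\nabla\Psi+\beta\nabla S,\qquad \v\cdot\nabla S=0,\qquad \v\cdot\nabla\beta=h,\label{cl}\\
\dv\u+c^{-2}\,\v\cdot\nabla h=0.\label{def}
\end{gather}
Define $\rho$ and $P$ from $h$ and $S$. Then the rotating flow with these values at $t=0$ solves \eqref{euler}.
\end{lemma}

\begin{proof}
Equation \eqref{def} and $\v\cdot\nabla S=0$ give $\dv(\rho\v)=0$, which is the conservation of mass. A rotating velocity satisfies $\p_t\u=-\Omega(\nabla(\K\cdot\u)+\curl\u\times\K)$. By \eqref{rot}, the momentum equation therefore reduces to $\curl\u\times\v=h\nabla S$. This follows from $\curl\u=\nabla\beta\times\nabla S$ and \eqref{cl}. The energy equation follows from the transport of $S$.
\end{proof}

Write
\[
\u=U\mathbf e_r+\e\w,\qquad S=\bar S+\e s,\qquad \Psi=\int_{r_s}^rU\,dr+\e\psi,
\]
and let $\bar\v=U\mathbf e_r-\Omega\K$. Since $\v\cdot\nabla h=-\v\otimes\v:\nabla\u+\Omega\u\cdot(\v\cdot\nabla)\K$, equation \eqref{def} takes the form
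\begin{equation}\label{weq}
\big(\mathrm{Id}-c^{-2}\v\otimes\v\big):\nabla\w+\mathbf b(x)\cdot\w=\e\,\mathsf q(\e,x,\w),
\end{equation}
where $\mathbf b$ and $\mathsf q$ are smooth functions determined by $\Omega$ and the background solution.

\subsection{The Rankine-Hugoniot conditions and the exit condition}
Let the front be $\Gamma=\{r=r_s+\e\eta\}$, with unit normal $\mathbf n$. Its normal speed is $\Omega\K\cdot\mathbf n$. The Rankine-Hugoniot conditions say that the tangential velocity and $h+\frac12|\v|^2$ are continuous, and that $\v\cdot\mathbf n$ and $S$ take the values behind a normal shock with upstream state $(\rho^-,\v^-\cdot\mathbf n,S^-)$.

The continuity of $h+\frac12|\v|^2$ is built into \eqref{rot}, which also holds upstream. The tangential velocity is continuous if $\beta=0$ and $\Psi=\int_{r_s}^rU^-dr$ on $\Gamma$. It therefore suffices to impose
\begin{equation}\label{rh}
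\beta=0,\qquad \psi=\mathsf p,\qquad s=\mathsf s,\qquad w_r=\mathsf n\qquad\text{on }\Gamma,
\end{equation}
where $w_r=\w\cdot\mathbf e_r$ and, with $d=U^-(r_s)-U(r_s)>0$,
\begin{equation}\label{rhlin}
\mathsf p=d\eta+\e\mathsf p_1,\quad \mathsf s=\alpha_1\eta+\alpha_2\eta_t+\e\mathsf s_1,\quad \mathsf n=\alpha_3\eta+\alpha_4\eta_t+\e\mathsf n_1 .
\end{equation}
The constants $\alpha_i$ depend only on $r_s$. The remainders are smooth in $\e$, in the parameters and in the point of $\mathbb S^2$. In addition, $\mathsf p_1$ depends smoothly on $\eta$, $\mathsf s_1$ on $(\eta,\nabla\eta)$, and $\mathsf n_1$ on $(\eta,\nabla\eta,\w)$.

The exit condition is equivalent to $h=\bar he^{\e s}$, that is,
\begin{equation}\label{exit}
\bar\v\cdot\w+\bar hs=\e\,\mathsf q_e(\e,\w,s)\qquad\text{on }r=R,
\end{equation}
with a smooth function $\mathsf q_e$.

\subsection{The linearized problem}\label{lin}
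In the rest of this section and in the Appendix, $\rho,h,c$ denote background values, and $M=U/c$. As $r\to\infty$, the ratios $\rho/\rho_0$, $c/c_0$ and $r^2U/U_0$ are analytic functions of $r^{-4}$ with limit $1$. Here $c_0^2=(\gamma-1)B$ does not depend on $r_s$, and $\rho_0U_0=j$. Define
\begin{gather*}
a=\rho r^2(1-M^2),\qquad b=\frac j{c^2},\qquad \kappa=\frac{\rho r^2}{c^2-U^2},\\
D=\p_t+U\p_r,\qquad N\phi=a\phi_r-b\phi_t,\\
\L\phi=(N\phi)_r-\frac ba(N\phi)_t-\kappa\phi_{tt}+\rho\Delta'\phi
=r^2\big(\dv(\rho\nabla\phi)-\rho D(c^{-2}D\phi)\big),
\end{gather*}
where $\nabla'$ and $\Delta'$ act on the unit sphere. For $\e=0$ and $\w=\nabla\phi$, the left side of \eqref{weq} is $\L\phi/(\rho r^2)$.

Let $\e=0$. Then $\beta=\bar\beta(r)=\int_{r_s}^rh/U\,dr$. With $\Phi=\psi+\bar\beta s$ we get $\w=\nabla\Phi-(hs/U)\mathbf e_r$, and the first order change of pressure is $\rho q$, where $q=-D\Phi$. The equations become
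\begin{equation}\label{linear}
Ds=0,\qquad \L\Phi=j\,(hs/U^2)_r ,
\end{equation}
and the exit condition is $q=0$. We also use
\begin{equation}\label{flux}
\M=\rho r^2\Big(w_r+\frac{Uq}{c^2}\Big)=N\Phi-\frac{jhs}{U^2},\qquad
\M_r+\rho\Delta'\Phi+\frac{\rho r^2}{c^2}q_t=0 .
\end{equation}
If $\eta_t=0$, the jump conditions for mass, momentum and energy give at $r_s$
\[
\M-js=0,\qquad q+Uw_r=-\frac{2Ud\eta}{r_s},\qquad q+Uw_r+hs=0 .
\]
Here we used $(\rho U^2+P)'=-2\rho U^2/r$ on both sides of the shock. Thus
\begin{equation}\label{static}
s=\frac{2U}{r_sh}\Phi,\qquad \M=js\qquad\text{at }r=r_s,\text{ if }\eta_t=0 .
\end{equation}

Let $Y_{\ell,k}$ be a spherical harmonic of degree $\ell$ proportional to $e^{ik\varphi}$. On its multiples $\p_t=-i\omega$, where $\omega=k\Omega$. For $\eta=Y_{\ell,k}/d$, the equations \eqref{linear} and the shock conditions \eqref{rh} form a Cauchy problem for ordinary differential equations on $[r_s,\infty)$, with $\Phi(r_s)=1$. Let $q_{\ell,\omega}(r)$ and $w_{\ell,\omega}(r)$ be the resulting coefficients of $q$ and $w_r$. The mode is neutral exactly when $q_{\ell,\omega}(R)=0$.

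\begin{proposition}\label{asym}
Fix $\ell\ge4$. There is a positive analytic function $c_\ell$ on $(r_1,\infty)$, constant on no interval, with the following property. Put
\[
C_\ell(r_s)=-\sin\frac{\pi(\ell+4)}6\,c_\ell(r_s),\qquad \Theta=\frac{\omega R}{c_0}-\frac{\ell\pi}2 .
\]
As $\omega\to0^+$ and $\omega R\to\infty$, the values $q=q_{\ell,\omega}(R)$ and $w=w_{\ell,\omega}(R)$ satisfy, for some $\mathsf A=\mathsf A(\omega,R,r_s)>0$,
\begin{gather}
|w|=\mathsf A\big(|\cos\Theta|+o(1)\big),\qquad \im(q\bar w)=c_0\mathsf A^2\big(\sin\Theta\cos\Theta+o(1)\big),\label{imZ}\\
\re(q\bar w)=U(R)\mathsf A^2\Big(\big(C_\ell(r_s)+o(1)\big)\omega^{\nu_\ell}R^2-1+o(1)\Big).\label{reZ}
\end{gather}
\end{proposition}

The proof is in the Appendix. The condition on $m$ in Theorem \ref{main} says that $C_m>0$.

\subsection{An auxiliary problem of mixed type}
Consider
\begin{equation}\label{aux}
\begin{cases}
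\L\phi+e^{ik}\p_i\p_k\phi+e^i\p_i\phi=F&\text{in }\D,\\
N\phi-\phi+e\,\phi_r=G_s&\text{on }r=r_s,\\
D\phi=G_e&\text{on }r=R,
\end{cases}
\end{equation}
with $e^{ik}=e^{ki}$. Write $|\cdot|_l$ for the norm of $H^l(\mathbb S^2)$, and let
\[
\|F\|_*=\|F\|_{H^{n-1/2}(\D)}+\|F\|_{H^n(r_s+1<r<R)} .
\]

\begin{lemma}\label{mixed}
There are constants $\Omega_0,C_0,K>0$, independent of $R$, such that the following holds for $0\le\Omega\le\Omega_0$ and $R\ge C_0$. If $\|e^{ik}\|_{H^n}+\|e^i\|_*+|e|_n$ is small enough, depending on $R$, then \eqref{aux} has a unique solution, and
\begin{gather}
\|\phi\|_{H^1(\D)}+\|(\phi,\nabla\phi)\|_{L^2(\p\D)}\le C_0R^K\big(\|F\|_{L^2}+|G_s|_0+|G_e|_0\big),\label{low}\\
\|\phi\|_{H^{n+1}(\D)}+\|\nabla\phi\|_{H^n(\p\D)}\le C(R)\big(\|F\|_*+|G_s|_n+|G_e|_n\big),\label{high}\\
|\phi(r_s)|_{n+1}\le C_0\big(\|F\|_{H^{n-1/2}(r<r_s+1)}+|G_s|_n+\|\phi\|_{L^2(\D)}\big).\label{local}
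\end{gather}
\end{lemma}

\begin{proof}
First let the coefficients $e$ vanish. Write $N=N\phi$, and let $\langle\cdot,\cdot\rangle$ and $|\cdot|$ refer to $L^2(\mathbb S^2)$. Let $\mathcal E$ be the left side of \eqref{low}, and let $\mathcal G$ be the sum of the three norms on its right side. The exponent $K$ may change from line to line.

The operator $\p_t$ is skew and commutes with $\Delta'$, and $\phi_r=(N+b\phi_t)/a$. Hence
\[
\frac d{dr}\langle N,\phi_t\rangle=\langle F,\phi_t\rangle .
\]
At $r_s$ we have $\langle N,\phi_t\rangle=\langle G_s,\phi_t\rangle$. At $R$ we have $N=(aG_e-\rho r^2\phi_t)/U$. Integration gives
\begin{equation}\label{diss}
|\phi_t(R)|^2+|N(R)|^2\le CR^K(\mathcal E\mathcal G+\mathcal G^2).
\end{equation}

For a Lipschitz function $f(r)$ put
\[
\mathcal H=f\Big(\frac{|N|^2}a+\kappa|\phi_t|^2-\rho|\nabla'\phi|^2\Big)+2\langle N,\phi\rangle .
\]
The same properties of $\p_t$ give
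\begin{multline}\label{mor}
\mathcal H'=\Big(\big(\tfrac fa\big)'+\tfrac2a\Big)|N|^2+\big((f\kappa)'-2\kappa\big)|\phi_t|^2\\
+\big(2\rho-(f\rho)'\big)|\nabla'\phi|^2+2\Big\langle F,\frac fa N+\phi\Big\rangle .
\end{multline}
Choose $f=(r-R_0)_+-\delta_0$, with $R_0$ large and then $\delta_0>0$ small. Recall that $a/r^2$, $\kappa/r^2$ and $\rho$ are constant up to $O(r^{-4})$. So the first coefficient in \eqref{mor} is at least $1/(2a)$ and the third is at least $\rho/2$. The second is nonnegative for $r\ge3R_0$. For $r\le3R_0$ the second term is absorbed by the third if $\Omega_0$ is small, because $|\phi_t|\le\Omega|\nabla'\phi|$. On the boundary, with a small constant $c_1>0$,
\begin{gather*}
\mathcal H(r_s)\ge c_1|\phi|_1^2-C|G_s|^2,\\
\mathcal H(R)\le CR^K(|N|^2+|\phi_t|^2)-c_1|\nabla'\phi|^2+2|N||\phi| .
\end{gather*}
We recover $|\phi(r)|$ from $|\phi(r_s)|$ by integrating $\phi_r$. Integrating \eqref{mor} and using \eqref{diss}, we obtain
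\[
\mathcal E^2\le CR^K\big(\mathcal E\mathcal G+\mathcal G^2+\mathcal E(\mathcal E\mathcal G+\mathcal G^2)^{1/2}\big),
\]
and \eqref{low} follows.

In these identities $F$ is paired only with $\phi$ and with $X\phi$, where $X$ is a Lipschitz vector field. The product $e^{ik}\p_i\p_k\phi\,X\phi$ is the divergence of a quadratic form in $\nabla\phi$ plus another such form. All the terms containing the coefficients $e$ are therefore bounded by a small multiple of $\mathcal E^2$. Thus \eqref{low} persists, and it implies uniqueness.

Next suppose that $e^i=0$ and $F\in H^n$. Project the three lines of \eqref{aux} onto the spherical harmonics of degree at most $L$. The multipliers above preserve this space, so \eqref{low} holds for the projected problem. That problem is a two-point boundary value problem for a system of ordinary differential equations, and uniqueness implies solvability.

The differential operator $\Lambda=(1-\Delta')^{n/2}$ commutes with $\L,N,D$ and with the projection. Its commutators with the perturbation terms are bounded in $L^2$ by a small multiple of the left side of \eqref{high}. We apply \eqref{low} to $\Lambda\phi$, and recover the radial derivatives from the equation, using $a>0$. This gives \eqref{high}, with $\|F\|_{H^n}$ on the right, uniformly in $L$. Now let $L\to\infty$.

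For small $\Omega_0$, the operator $\L$ is uniformly elliptic on $r_s<r<r_s+3$. It is coercive there with the oblique condition at $r_s$ and the Dirichlet condition at $r_s+3$. Given a general $F$, cut it off to $r<r_s+2$, solve this elliptic problem for the perturbed operator in $H^{n+3/2}$, and cut off the solution near $r_s+3$. Subtracting the result leaves a source in $H^n$. The term $e^i\p_i\phi$ is then included by a Neumann series, since $\|e^i\p_i\phi\|_*\le C\|e^i\|_*\|\phi\|_{H^{n+1}}$. Finally, \eqref{local} follows from the local $H^{n+3/2}$ estimate for the oblique problem, which involves the coefficients only on $r<r_s+1$.
\end{proof}

\subsection{Neutral modes and the absence of resonances}
By Proposition \ref{asym} we can choose $[r_a,r_b]\subset I$ so that $C_m(r_a)\ne C_m(r_b)$.

\begin{proposition}\label{rect}
For all large $R$ there are closed intervals $J$, in number and size as in Theorem \ref{main}, such that on the rectangle $\mathcal R=J\times[r_a,r_b]$ of parameters $(\Omega,r_s)$ the following holds.
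\begin{enumerate}[(a)]
\item We have $w_{m,m\Omega}(R)\ne0$. Let $Z=q_{m,m\Omega}(R)\overline{w_{m,m\Omega}(R)}$. Then $\im Z$ has opposite strict signs on the two sides $\Omega=\mathrm{const}$, and $\re Z$ has opposite strict signs on the two sides $r_s=\mathrm{const}$.
\item We have $q_{\ell,k\Omega}(R)\ne0$ whenever $k\in m\mathbb Z$, $|k|\le\ell$ and $(\ell,|k|)\ne(m,m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<t_1<t_2$ so that $tC_m(r_a)-1$ and $tC_m(r_b)-1$ have opposite strict signs for all $t\in[t_1,t_2]$. For an integer $l$ let
\[
J=\Big\{\Omega:\ \Big|\frac{m\Omega R}{c_0}-\frac{m\pi}2-l\pi\Big|\le\frac\pi4\Big\}.
\]
We keep those intervals on which $t_1\le(m\Omega)^{\nu_m}R^2\le t_2$. Since $\nu_m>2$, their number is comparable to $R^{1-2/\nu_m}$, and on them $\Omega\to0$ and $\Omega R\to\infty$. Part (a) follows from \eqref{imZ} and \eqref{reZ}. For (b) we may assume $k\ge0$, by conjugation.

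{\bf Case 1: $k=0$.} By \eqref{static}, $s$ is a positive constant and $\M(r_s)>0$. By \eqref{flux},
\[
a\Phi'=\M+jhs/U^2,\qquad \M'=\ell(\ell+1)\rho\Phi .
\]
Hence $\Phi$, $\Phi'$ and $\M$ stay positive, and $q=-U\Phi'<0$. This is the sign structure found in \cite{W} for steady perturbations.

{\bf Case 2: $k>0$ and $\ell\ge\ell_1$,} where $\ell_1$ is large and independent of $R$. Put $\varsigma=\ell^{-1}+\Omega$ and $\omega=k\Omega\le\ell\Omega$. By \eqref{rhlin}, both $s$ and $N\Phi(r_s)$ are $O(\varsigma\ell)$. The source in \eqref{linear} is $O(\varsigma^2\ell^2r^6)$. If $q(R)=0$, then \eqref{low} gives
\begin{equation}\label{poly}
\sup|\Phi|\le C\ell^2R^K .
\end{equation}

We show that $\Phi$ is in fact much larger. Let $E=\exp(-i\omega\int_{r_s}^rb/a)$. The function $y=\re(\Phi/E)$ satisfies
\begin{gather*}
(ay')'-Vy=O(\varsigma^2\ell^2r^6),\qquad V=\ell(\ell+1)\rho-\omega^2\kappa,\\
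y(r_s)=1,\qquad y'(r_s)=O(\varsigma\ell).
\end{gather*}
On $[r_s,\Omega^{-1/2}]$ we have $V\ge c_1\ell^2$. For a suitable constant $C_1$, the function $z=y-C_1\varsigma^2r^6$ therefore satisfies $(az')'\ge Vz$ there, and $z(r_s)\ge\frac12$. As long as $z>0$, the quotient $g=az'/z$ obeys
\[
g'\ge c_1\ell^2-Cg^2/r^2,\qquad g(r_s)\ge-C\varsigma\ell .
\]
Since $\varsigma$ is small, $g$ increases until it reaches $c_2\ell r$, for a small constant $c_2>0$. This happens within the distance $C/\ell$, and afterwards $g\ge c_2\ell r$. Hence $|\Phi(r)|\ge z(r)\ge c_3(r/r_s)^{c_3\ell}$ on $[r_s,\Omega^{-1/2}]$. The right endpoint is comparable to $R^{1/\nu_m}$, so this contradicts \eqref{poly} if $\ell_1$ is large.

{\bf Case 3: $k>0$ and $m<\ell<\ell_1$.} There are finitely many such pairs. For each of them $(k\Omega)^{\nu_\ell}R^2\to0$, because $\nu_\ell>\nu_m$. By \eqref{reZ}, $\re(q\bar w)<0$ for large $R$.
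\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Fix a large $R$ and one of the rectangles $\mathcal R$. For symmetric vector fields on $\D$ put
\[
\|\w\|_{\mathbb X}=\|\w\|_{H^n(\D)}+\|\w\|_{H^n(\p\D)} .
\]
Shells with different $r_s$ are identified by an affine change of $r$. Let $(\Omega,r_s)\in\mathcal R$, let $(\hat\w,\hat\eta)$ be symmetric and lie in a bounded subset of $\mathbb X\times H^{n+1}(\mathbb S^2)$, and let $\e\ge0$ be small in terms of $R$ and of that set. We shall define a new pair $(\w,\eta)$.

Below, $C_0$ is independent of $R$, while $C$ may depend on $R$. Neither depends on the bounded set. The terms $O(\e)$ may depend on both. All the constructions preserve the symmetry.

{\bf Step 1. The domain.} Fix $\delta<1/2$ such that the background solution is defined for $r\ge r_s-3\delta$. By a bounded linear operator commuting with $O(3)$, extend $\hat\eta$ from the sphere $r=r_s$ to a function $\tilde\eta\in H^{n+3/2}(\mathbb R^3)$ supported in $|r-r_s|<\delta$. The diffeomorphism
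\[
\mathcal X(x)=x+\e\tilde\eta(x)\mathbf e_r
\]
maps $\D$ onto the region between $\Gamma=\{r=r_s+\e\hat\eta\}$ and the exit. We identify functions on that region with their compositions with $\mathcal X$. Derivatives are taken in the physical variables.

Extend $\hat\w$ in $H^n$, by reflection in $r$, to $\D'=\{r_s-2\delta<r<R+1\}$. Define $\hat\v,\hat h,\hat c$ from $\hat\u=U\mathbf e_r+\e\hat\w$ by \eqref{rot}. Evaluate $\mathsf p,\mathsf s,\mathsf n$ at $(\hat\w,\hat\eta)$. By \eqref{rhlin},
\begin{equation}\label{data}
|\mathsf s|_n+|\mathsf n|_n+|\mathsf p|_n+|\mathsf p_t|_n\le C_0\big(\Omega|\hat\eta|_{n+1}+|\hat\eta|_n\big)+O(\e).
\end{equation}

{\bf Step 2. The entropy and the rotational part of the velocity.} Solve in $\D'$
\[
\hat\v\cdot\nabla s=0,\qquad \hat\v\cdot\nabla\beta=\hat h,\qquad s|_\Gamma=\mathsf s,\qquad \beta|_\Gamma=0 .
\]
The radial component of $\hat\v$ is positive. After composition with $\mathcal X$, these are transport equations on $\mathbb S^2$, with $r$ as time and with coefficients in $H^n$. The usual energy estimate bounds $s$ by $C|\mathsf s|_n$, and $\beta$ by $C$, in $H^n(\mathbb S^2)$ on every sphere. The equations then give the same bounds in $H^n(\D')$. Also $\|s\|_{H^1}\le C|\mathsf s|_1$.

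Let $\chi$ be a radial cutoff, supported in $\D'$ and equal to $1$ near $[r_s-\delta,R]$. Take the Helmholtz decomposition in $\mathbb R^3$:
\[
\chi\beta\nabla s=\m+\nabla\pi,\qquad \dv\m=0,\qquad \pi\to0\ \text{at infinity}.
\]
Since $\curl\m=\nabla(\chi\beta)\times\nabla s$, we have $\|\m\|_{H^n}\le C|\mathsf s|_n$ and $\|\m\|_{H^1}\le C|\mathsf s|_1$.

The derivative $\m'=(\hat\v\cdot\nabla)\m$ is as regular as $\m$. Indeed, where $\chi=1$, the Lie derivative of $d\beta\wedge ds$ along $\hat\v$ is $d\hat h\wedge ds$. Hence
\[
\dv\m'=\sum_{i,k}\p_i\hat v_k\,\p_km_i,\qquad
\curl\m'=\nabla\hat h\times\nabla s-\sum_k\nabla m_k\times\nabla\hat v_k .
\]
Both right sides lie in $H^{n-1}$. The interior div-curl estimate gives $\m'\in H^n$ near $\overline\D$. The transport estimate, applied to $(\hat\v\cdot\nabla)\m=\m'$, then bounds the traces of $\m$ in $H^n(\p\D)$. Since $\beta=0$ on $\Gamma$, the tangential derivatives of $\pi$ there are the tangential components of $-\m$. Altogether,
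\begin{equation}\label{mest}
|s(R)|_n+\|\m\|_{\mathbb X}+\|\m'\|_{H^n(\D)}+|\pi(r_s)|_{n+1}\le C|\mathsf s|_n .
\end{equation}

On $r<r_s+2$ the transport estimates have constants independent of $R$, and the div-curl estimates are local up to norms of lower order. Therefore
\begin{equation}\label{mloc}
\|(\m,\m')\|_{H^n(r_s<r<r_s+1)}+|\m(r_s)|_n+|\pi(r_s)|_{n+1}\le C_0|\mathsf s|_n+C|\mathsf s|_1 .
\end{equation}

{\bf Step 3. The potential and the new front.} We look for $\w=\nabla\phi+\m$. Because $\dv\m=0$, the only derivative of $\m$ that enters \eqref{weq} is $\m'$. We solve
\begin{equation}\label{phi}
\begin{cases}
\big(\mathrm{Id}-\hat c^{-2}\hat\v\otimes\hat\v\big):\nabla^2\phi+\mathbf b\cdot\nabla\phi
=\hat c^{-2}\hat\v\cdot\m'-\mathbf b\cdot\m+\e\mathsf q(\e,x,\hat\w),\\
a(\phi_r+m_r-\mathsf n)-(b\p_t+1)(\phi-\pi-\mathsf p)=0\quad\text{on }\Gamma,\\
\bar\v\cdot(\nabla\phi+\m)+\bar hs=\e\mathsf q_e(\e,\hat\w,s)\quad\text{on }r=R .
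\end{cases}
\end{equation}
In the second line $a$ and $b$ are evaluated at $r_s$, and $\p_t$ acts on traces, viewed as functions on $\mathbb S^2$.

Compose with $\mathcal X$ and multiply the first line by $\bar\rho r^2$. Then \eqref{phi} has the form \eqref{aux}, and the coefficients $e$ are $O(\e)$ in the norms of Lemma \ref{mixed}. The second derivatives of $\tilde\eta$ occur only in $e^i$; they belong to $H^{n-1/2}$ and vanish for $r>r_s+1$. So $\phi$ exists and is unique. Define
\begin{equation}\label{new}
\w=\nabla\phi+\m,\qquad \eta=\hat\eta+d^{-1}(\phi-\pi-\mathsf p)\big|_\Gamma .
\end{equation}
By \eqref{high}, \eqref{data} and \eqref{mest},
\begin{equation}\label{west}
\|\w\|_{\mathbb X}\le C|\hat\eta|_{n+1}+O(\e).
\end{equation}

By \eqref{rhlin}, $\eta=d^{-1}(\phi-\pi)|_\Gamma+O(\e)$ in $H^{n+1}$. Estimate \eqref{low} and the $H^1$ bounds of Step 2 give $\|\phi\|_{L^2}\le C|\hat\eta|_2+O(\e)$. Combining \eqref{local}, \eqref{data} and \eqref{mloc}, we find
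\[
|\eta|_{n+1}\le C_0\Omega|\hat\eta|_{n+1}+C|\hat\eta|_n+O(\e).
\]
Since $\Omega\to0$ as $R\to\infty$, we may assume that $C_0\Omega\le\frac12$. Thus
\begin{equation}\label{eest}
|\eta|_{n+1}\le\tfrac12|\hat\eta|_{n+1}+C|\hat\eta|_n+O(\e).
\end{equation}

Give bounded subsets of $\mathbb X\times H^{n+1}$ the topology of $H^{n-1}\times H^n$, in which closed balls are compact. The map $(\e,\Omega,r_s,\hat\w,\hat\eta)\mapsto(\w,\eta)$ is continuous in this topology, including at $\e=0$. Indeed, along a convergent sequence of inputs the functions $s,\beta,\m,\pi,\phi$ are bounded in the above norms. Every limit point solves the limiting linear problems, whose solutions are unique.

{\bf Step 4. The map at $\e=0$.} When $\e=0$, the output does not depend on $\hat\w$, and $\eta=T\hat\eta$ with a linear operator $T$. Let $\hat\eta=Y=Y_{\ell,k}$. Then $s$ and $\pi$ are radial multiples of $Y$. The function $\Phi=\phi-\pi+\bar\beta s$ solves \eqref{linear}, with $D\Phi=0$ at $R$.

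Subtract from $\Phi$ the solution of the Cauchy problem of Section \ref{lin} with $\eta=Y$. The difference solves \eqref{aux} with vanishing coefficients $e$ and with
\[
F=0,\qquad G_s=0,\qquad G_e=d\,q_{\ell,k\Omega}(R)\,Y .
\]
Let $z_{\ell,k}(r)Y$ be the solution of the same problem with $G_e=Y$. Then
\begin{equation}\label{T}
TY_{\ell,k}=\big(1+z_{\ell,k}(r_s)\,q_{\ell,k\Omega}(R)\big)Y_{\ell,k}.
\end{equation}
The number $z_{\ell,k}(r_s)$ depends continuously on the parameters. It is not zero, since otherwise $z_{\ell,k}$ would have zero Cauchy data at $r_s$. By Proposition \ref{rect}(b), $1-T$ is therefore nonzero on every symmetric harmonic except the critical ones, $\sin^m\theta\,e^{\pm im\varphi}$. By continuity and compactness,
\begin{equation}\label{close}
|\eta-T\hat\eta|_n\to0\quad\text{as }\e\to0,
\end{equation}
uniformly on bounded sets and on $\mathcal R$.

{\bf Step 5. The fixed point.} Let $Y_*=\sin^m\theta\cos m\varphi$, and let $L>m$. Let $\Pi_1$ be the projection onto the noncritical symmetric harmonics of degree at most $L$. Let $\Pi_2$ be the projection onto those of degree greater than $L$. The solution class $\Xi$ consists of all $(\hat\w,\hat\eta,\Omega,r_s)$ with $(\Omega,r_s)\in\mathcal R$ and
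\[
\hat\eta=Y_*+\Pi_1\hat\eta+\Pi_2\hat\eta,\quad |\Pi_1\hat\eta|_{n+1}\le1,\quad |\Pi_2\hat\eta|_{n+1}\le\varrho_1,\quad \|\hat\w\|_{\mathbb X}\le\varrho_2 .
\]
It is convex and compact. On $\Xi$, estimate \eqref{eest} gives
\[
|\Pi_2\eta|_{n+1}\le\Big(\frac12+\frac CL\Big)\varrho_1+C+O(\e).
\]
Choose $L$ large, then $\varrho_1$, then $\varrho_2$ according to \eqref{west}, and finally $\e_0$. In this way we obtain $|\Pi_2\eta|_{n+1}\le\varrho_1$ and $\|\w\|_{\mathbb X}\le\varrho_2$ for $\e<\e_0$. Put
\[
\eta^{\rm new}=Y_*+(1-T)^{-1}\Pi_1(\eta-T\hat\eta)+\Pi_2\eta .
\]
The inverse acts on a finite dimensional space and is bounded uniformly on $\mathcal R$. By \eqref{close}, the middle term has $H^{n+1}$ norm at most $1$ if $\e_0$ is small.

It remains to update the parameters. Write the critical component of $\eta-\hat\eta$ as $\re(\zeta\sin^m\theta\,e^{im\varphi})$, and put
\[
\mathcal Z=\zeta\;\overline{w_{m,m\Omega}(R)}\big/z_{m,m}(r_s).
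\]
By \eqref{T} and \eqref{close}, $\mathcal Z\to Z$ uniformly on $\Xi$ as $\e\to0$. For small $\e_0$, the function $\mathcal Z$ thus has the signs in Proposition \ref{rect}(a). Choose the two signs in the vector $(\pm\im\mathcal Z,\pm\re\mathcal Z)$ so that its normal component points strictly inward on each side of $\mathcal R$. Let $(\Omega,r_s)^{\rm new}$ be the point of $\mathcal R$ nearest to
\[
(\Omega,r_s)+(\pm\im\mathcal Z,\pm\re\mathcal Z).
\]

We have defined a continuous map
\[
(\hat\w,\hat\eta,\Omega,r_s)\mapsto\big(\w,\eta^{\rm new},(\Omega,r_s)^{\rm new}\big)
\]
from $\Xi$ to itself. By Schauder's theorem it has a fixed point. The inward signs exclude the boundary of $\mathcal R$, so $\mathcal Z=0$ and $\zeta=0$ there. The identity $\eta^{\rm new}=\hat\eta$ gives $\Pi_1\eta=\Pi_1\hat\eta$ and $\Pi_2\eta=\Pi_2\hat\eta$. Hence $(\w,\eta)=(\hat\w,\hat\eta)$.

{\bf Step 6. The fixed point is a rotating shock.} Put $\psi=\phi-\pi$. Behind the front we have $\w=\nabla\psi+\beta\nabla s$, so \eqref{cl} holds. The first and third lines of \eqref{phi} are now \eqref{weq} and \eqref{exit}. Since $\eta=\hat\eta$, formula \eqref{new} gives $\psi=\mathsf p$ on $\Gamma$. The second line of \eqref{phi} then gives $w_r=\mathsf n$. Thus \eqref{rh} holds.

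By Lemma \ref{clebsch} we obtain a rotating solution of \eqref{euler}, and its restriction to $\mathcal N$ satisfies \eqref{bc}. The functions $\w$ and $s$ are bounded in $H^n\subset C^2$. For small $\e$, the entropy condition and subsonicity are therefore inherited from the background solution. This proves (ii).

By \eqref{close}, every limit point of $\eta$ as $\e\to0$ is fixed by the limiting operator $T$. By \eqref{T} and Proposition \ref{rect}(b), it has no noncritical component, so it equals $Y_*$. This proves (i). Finally, the flow is invariant under the rotation by $2\pi/m$, and the coefficient of $e^{im\varphi}$ in $\eta$ is not zero. This proves (iii). There are finitely many intervals $J$, so one $\e_0$ serves for all of them. \qed

\section{Appendix}

We prove Proposition \ref{asym}. Put
\[
\sigma=-i\omega,\qquad \lambda=\ell(\ell+1),\qquad V=\lambda\rho-\omega^2\kappa,\qquad p=\frac{\ell+4}3 .
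\]

\subsection{The homogeneous equation}
Let $\mathsf Y_1,\mathsf Y_2$ be the multiples of the spherical Bessel functions of the first and second kind, of order $\ell$ and argument $\omega r/c_0$, that behave like $r^\ell$ and $r^{-\ell-1}$ as $\omega r\to0$. Put
\[
\vartheta=r^{-1}+\omega,\qquad \mu_1=r^\ell(1+\omega r)^{-\ell-1},\qquad \mu_2=r^{-\ell-1}(1+\omega r)^\ell .
\]
Then $|\mathsf Y_i^{(l)}|\le C_l\vartheta^l\mu_i$, the product $r^2\vartheta\mu_1\mu_2$ equals $1$, and $\mu_1/\mu_2$ is increasing.

For a solution of $(ay')'=Vy$ write
\[
y=k_1\mathsf Y_1+k_2\mathsf Y_2,\qquad ay'=\rho_0r^2(k_1\mathsf Y_1'+k_2\mathsf Y_2').
\]
The coefficients of the equation differ from those of the Bessel equation by factors $1+O(r^{-4})$. So $(k_1,k_2)$ solves a linear system with
\[
\mu_i|k_i'|\le Cr^{-4}\vartheta\,(\mu_1|k_1|+\mu_2|k_2|).
\]
We solve it by contraction on $[R_1,\infty)$, where $R_1$ is large and independent of $\omega$. For $y_2$ we prescribe $(k_1,k_2)(\infty)=(0,1)$. For $y_1$ we prescribe $k_1(\infty)=1$ and $k_2(R_1)=0$. Continuing to $[r_s,R_1]$, we obtain real solutions with
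\begin{equation}\label{bessel}
|y_i-\mathsf Y_i|+\vartheta^{-1}|y_i'-\mathsf Y_i'|\le C(r^{-3}+\omega^3)\mu_i,\qquad |y_i^{(l)}|\le C_l\vartheta^l\mu_i .
\end{equation}
Their Wronskian is $W=a(y_1'y_2-y_1y_2')=(2\ell+1)\rho_0$.

As $\omega\to0$, $y_2$ converges in $C^1_{\rm loc}$ to the solution $y_0\sim r^{-\ell-1}$ of $(ay')'=\lambda\rho y$. Integration from infinity shows that $y_0>0>y_0'$ on $[r_s,\infty)$.

\subsection{Variation of constants}
Let
\[
E=\exp\Big(\sigma\int_{r_s}^r\frac ba\Big),\qquad \tau=\int_{r_s}^r\frac{dr}{U(1-M^2)},\qquad \tilde s=\frac sE=s(r_s)e^{i\omega\tau}.
\]
We use the variables of the acoustic energy flux \cite{Mo,F}:
\[
X_1=\frac{\Phi+hs/\sigma}{E}=-\frac{q+Uw}{\sigma E},\qquad X_2=\frac\M E .
\]
By \eqref{linear} and \eqref{flux},
\[
X_1'=\frac{X_2}a+\frac{h'\tilde s}\sigma,\qquad X_2'=VX_1-\frac{\lambda\rho h\tilde s}\sigma .
\]
Write $X_1=A_1y_1+A_2y_2$ and $X_2=a(A_1y_1'+A_2y_2')$. The functions $\mathcal I_i=y_iX_2-ay_i'X_1$ satisfy $\mathcal I_2=WA_1$, $\mathcal I_1=-WA_2$, and
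\begin{equation}\label{Ieq}
\mathcal I_i'=-\frac{\tilde s}\sigma\big(\lambda\rho hy_i+ah'y_i'\big)
=-\frac{\tilde s}\sigma\big((hay_i')'+\omega^2\kappa hy_i\big).
\end{equation}

The derivative $\tau'$ is comparable to $r^2$. By \eqref{bessel}, each integration by parts against $e^{i\omega\tau}$ gains the factor
\begin{equation}\label{gain}
\frac{\vartheta}{\omega r^2}=\frac1{\omega r^3}+\frac1{r^2}.
\end{equation}
Two integrations by parts in the first form of \eqref{Ieq} show that $\mathcal I_i(\infty)$ exists. For $\omega R\ge1$ they also give
\[
|\mathcal I_i(R)-\mathcal I_i(\infty)|\le C\omega^{-2}R^{-2}\mu_i(R).
\]
One integration by parts in the second form, with $a\tau'=j/U^2$, gives
\begin{equation}\label{Iinf}
\mathcal I_i(\infty)=\big(y_i\M-ay_i'\big)(r_s)-s(r_s)\int_{r_s}^\infty e^{i\omega\tau}h\Big(\frac{jy_i'}{U^2}-\sigma\kappa y_i\Big)dr .
\end{equation}
The last integral is the limit of integrals with smooth cutoffs. By \eqref{static}, as $\omega\to0$,
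\[
s(r_s)\to s_0=\frac{2U}{r_sh}\Big|_{r_s}>0,\qquad \M(r_s)\to js_0 .
\]

Split the integral in \eqref{Iinf} by a smooth cutoff at $r\sim T_0\omega^{-1/3}$, where $T_0\ge1$. On the outer part the factor \eqref{gain} is at most $C(\omega^{1/3}r)^{-2}$. Repeated integration by parts bounds that part by $CT_0^{-1}\omega^{(\ell-3)/3}$ for $i=2$, and by $CT_0^{-1}\omega^{-p}$ for $i=1$.

For $i=2$ the inner integrand is $O(r^{2-\ell})$, which is integrable because $\ell\ge4$. By dominated convergence, $\mathcal I_2(\infty)\to s_0\mathcal J$, where
\[
\mathcal J=\Big(jy_0+\frac{a|y_0'|}{s_0}\Big)(r_s)+j\int_{r_s}^\infty\frac{h|y_0'|}{U^2}\,dr>0 .
\]

For $i=1$ we substitute $r=\omega^{-1/3}\xi$ and use $\tau=r^3/(3U_0)+O(1)$ and $h\to B$. We let $\omega\to0$ and then $T_0\to\infty$. The oscillatory integral that appears is
\[
\int_0^\infty\xi^{\ell+3}e^{i\xi^3/(3U_0)}d\xi=\tfrac13\Gamma(p)(3U_0)^pe^{i\pi p/2}.
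\]
Thus, at $r=R$,
\begin{gather}
A_1=\frac{s_0\mathcal J}W+o(1),\label{A1}\\
A_2=\frac{s_0}W\,\ell B\rho_0\Gamma(p)(3U_0)^{p-1}\,\omega^{-p}\big(e^{i\pi p/2}+o(1)\big)+O(\omega^{-\ell-3}R^{-3}).\label{A2}
\end{gather}

\subsection{The values at the exit}
By \eqref{A2}, $|A_2|\mu_2(R)=o(\mu_1(R))$. Put
\[
\mathsf A=\frac{s_0\mathcal J}{W}\,\frac{(2\ell+1)!!}{R}\Big(\frac{c_0}\omega\Big)^\ell .
\]
From \eqref{bessel}, \eqref{A1} and the behavior of the Bessel function at infinity, we get
\[
q=ic_0E\mathsf A\big(\sin\Theta+o(1)\big),\qquad w=E\mathsf A\big(\cos\Theta+o(1)\big).
\]
Since $|E|=1$, this proves \eqref{imZ}.

The real part of $q\bar w$ is much smaller than its imaginary part. We obtain it by computing the flux $\re\big((q+Uw)\overline\M\big)$ in two ways:
\[
\rho r^2(1+M^2)\re(q\bar w)+j\Big(|w|^2+\frac{|q|^2}{c^2}\Big)=-\omega W\im\big(A_2\overline{A_1}\big).
\]
At $R$ the second term on the left is $j\mathsf A^2(1+o(1))$. Divide by $j\mathsf A^2$ and insert \eqref{A1} and \eqref{A2}. The last term of \eqref{A2} contributes $O(\omega^{\ell-2}R^{-1})=o(1)$. Since $2\ell+1-p=\nu_\ell$ and $j=\rho r^2U$, we obtain \eqref{reZ} with
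\[
c_\ell(r_s)=\frac{\ell(2\ell+1)B\,\Gamma(p)}{j\,((2\ell+1)!!)^2c_0^{2\ell}}\cdot\frac{\rho_0^2(3U_0)^{p-1}}{\mathcal J}.
\]

It remains to see that $c_\ell$ is not constant. The subsonic flows for different $r_s$ have the same $j$ and $B$. Hence $U$ and $r_*^2\rho$ are fixed functions of $r/r_*$, where $r_*=r_*(r_s)<r_s$ is the sonic radius of the subsonic flow. It follows that
\[
c_\ell(r_s)=r_*^{\nu_\ell-2}\,\mathsf c(r_s/r_*),
\]
with a fixed positive analytic function $\mathsf c$ on $(1,\infty)$. The radius $r_*$ is analytic in $r_s$. As $r_s\to\infty$, the Mach number behind the shock tends to $((\gamma-1)/2\gamma)^{1/2}\in(0,1)$. So $r_s/r_*$ has a limit in $(1,\infty)$, and $c_\ell\to\infty$. Being analytic, $c_\ell$ is constant on no interval. \qed

\end{document}
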